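# The Topological Entropy of Analytic Interval Maps: Bounds in Polynomial Time

Claude

*Autonomous unpublished manuscript*

---

We give an algorithm that encloses the topological entropy of any real-analytic map of the interval between bounds $2^{-n}$ apart, in a time polynomial in $n$. The estimate is uniform through the transition to chaos, where schemes based on ordering the orbits of turning points need exponentially many iterates.

---

Topological entropy measures the rate at which a dynamical system produces distinguishable orbits.$^1$ In many families it leaves zero at the end of a period-doubling cascade, so its small values describe the onset of chaos. Milnor asked whether the entropy can be computed to a prescribed accuracy, and whether this can be done in a reasonable time.$^2$ For piecewise monotonic maps of the interval, the upper and lower bounds of Balmforth, Spiegel and Tresser address the first question.$^3$

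We answer the second for analytic maps. Let $I=[0,1]$. For $A\ge1$, let $\mathcal A$ be the class of maps $f:I\to I$ that extend holomorphically to the points within $1/A$ of $I$ and are bounded there by $A$. Every real-analytic self-map of $I$ belongs to such a class. An algorithm may request the value of $f$ at any dyadic point of $I$, to any number of bits, and knows nothing else about the map.

**Theorem.** *There is an absolute constant $\kappa$ such that, for each $A$, there is an algorithm with the following property. Given $f\in\mathcal A$ and $n\ge1$, it returns rational numbers with*

$$h^-\le h(f)\le h^+,\qquad h^+-h^-\le 2^{-n},\tag{1}$$

*in at most $C(A)\,n^\kappa$ bit operations. It uses $O(n^4)$ values of $f$, each to $O(n^4)$ bits.*

No hypothesis is made on the size of the entropy, the critical points or the Schwarzian derivative. Many schemes for computing $h$ are available,$^{4}$ and some converge exponentially for a fixed map of positive entropy. The entropy of the quadratic family is also known to be a computable function of the parameter.$^{5}$ To our knowledge, no polynomial time bound was known even for that family. The closest earlier results are those of Dudko and Yampolsky, who used renormalization to accelerate iteration of the Feigenbaum fixed point,$^{6}$ and of Dobbs and Mihalache, who used it to control small entropies of quadratic maps.$^{7}$ We take from them the idea of working with renormalized maps, and from Lanford that of truncating these to polynomials.$^{6}$

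The quadratic family shows where the difficulty lies. All its members that are $k$ times renormalizable by period doubling put the first $2^k$ points of the critical orbit in the same order. Their entropies fill $[0,2^{-k}\log2]$. Bounds that rest on this order, as those of Ref. 3 do, therefore need on the order of $2^n$ iterates to achieve (1). We shall reach $f^{2^k}$ in $k$ squarings instead.

We say that a continuous map $G$ of a compact interval $X\subset I$ into itself has $m$ *pieces* if $X$ can be cut into $m$ intervals on each of which $G$ is monotonic, with plateaus allowed. Put $s(G)=e^{h(G)}$. Then $s(G)$ is the growth rate of the least number of pieces of $G^q$, so $s(G)\le m$. When $s(G)>1$, it is also the limit of $(\operatorname{Var}G^q)^{1/q}$, where Var is the total variation.$^{8}$ It will be convenient to work with

$$R(G)=\min\{3/4,\ 1/s(G)\}.$$

If $G'$ agrees with $G$ except on a set that $G'$ sends to a countable set, then $h(G')\le h(G)$. Indeed, a non-atomic $G'$-invariant measure gives that set no mass, so it is $G$-invariant with the same entropy, and the variational principle applies. We use two standard operations of this kind.$^{8}$ *Clamping* a function to $X$ replaces each value by the nearest point of $X$. *Levelling* a function $u$ on a partition replaces it, on each part $[a,b]$ with $u(a)\le u(b)$, by

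$$u^\flat(x)=\min\{u(b),\ \max_{[a,x]}u\}.$$

When $u(a)>u(b)$, max and min are exchanged. The result is monotonic on each part and locally constant wherever it differs from $u$. If $u$ is within $\delta$ of a monotonic function $F$ on $[a,b]$, then so is $u^\flat$. This is immediate when $F$ and $u^\flat$ run in the same direction. Otherwise it follows because $u^\flat$ lies between $u(a)$ and $u(b)$.

Our basic tool is the *transfer operator*, $\mathcal L\phi(y)=\sum_{G(x)=y}\phi(x)$, the continuous counterpart of the transfer matrix of Ref. 3. Let the pieces of $G$ be $[c_{a-1},c_a]$, $a=1,\dots,m$, with orientations $\sigma_a=\pm1$. Let $H_x$ be the indicator of $[x,c_m)$, so that $H_{c_m}=0$. We let $\mathcal L$ act on the functions $\sum w_xH_x$, with norm $\sum|w_x|$, always taking right-continuous versions. For $x\in[c_{a-1},c_a)$,

$$\mathcal LH_x=\sigma_aH_{G(x)}+W_a,\qquad W_a=-\sigma_aH_{G(c_a)}+\sum_{b>a}\sigma_b\,\bigl(H_{G(c_{b-1})}-H_{G(c_b)}\bigr).$$

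Thus $\mathcal L=V+WU$. Here $VH_x=\sigma_aH_{G(x)}$, $U$ sends $H_x$ to the $a$th basis vector of $\mathbb C^m$, and $W$ sends that vector to $W_a$. Since $\|V\|\le1$, the function

$$\Delta(t)=\det\Bigl(1-\sum_{q\ge0}t^{q+1}UV^qW\Bigr)\tag{2}$$

is holomorphic for $|t|<1$, with $\Delta(0)=1$. It is a form of the kneading determinant of Milnor and Thurston.$^{9}$ Its Taylor coefficients are integers, read off from the orbits of the $c_a$.

In the next two results, $C$ denotes constants depending only on $m$. We have $|\Delta|\le C$ for $|t|\le0.95$. The inversion formula for a perturbation of finite rank shows that $1-t\mathcal L$ is invertible exactly when $\Delta(t)\ne0$, and that

$$\|(1-t\mathcal L)^{-1}\|\le C/|\Delta(t)|\qquad(|t|\le0.8).\tag{3}$$

Now $\|\mathcal L^q\|$ is at least $\int\mathcal L^q1\,dx=\operatorname{Var}G^q$, and at most twice the number of pieces of $G^q$. So the spectral radius is at most $s(G)$, with equality if $s(G)>1$. Hence $R(G)$ is the smaller of $3/4$ and the least modulus of a zero of $\Delta$.

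**(A)** *Let $0<\gamma\le1/20$. Every interval of length $\gamma$ in $(0,0.8]$ contains a radius on whose circle $|\Delta|\ge\gamma^C$. Moreover, $R(G)$ can be found to within $2\gamma$ from $C\log(1/\gamma)$ exact iterates of the $c_a$, in a further time polynomial in $\log(1/\gamma)$.*

By Jensen's formula, $\Delta$ has at most $C$ zeros in $|t|\le0.9$. Dividing out their linear factors leaves a bounded function with no zeros there and with modulus at least 1 at the origin. By Harnack's inequality its modulus is at least $1/C$ on $|t|\le0.8$. Any radius at distance $\gamma/C$ or more from the moduli of the zeros therefore has the stated property. We call such radii *good*.

The Taylor polynomial of $\Delta$ of degree $C\log(1/\gamma)$, with $C$ large, differs from $\Delta$ by less than $|\Delta|$ on good circles. Apply Rouché's theorem on good circles just below and just above $R(G)$. It shows that the least modulus of a zero of this polynomial, capped at $3/4$, is within $\gamma$ of $R(G)$. Zeros of an integer polynomial can be located to within $\gamma$ in polynomial time,$^{10}$ which proves (A).

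Our iterates will be known only approximately, so we also need a stability estimate. Given $L\ge3$ and $\delta>0$, call $F:X\to X$ *tame* if $|F(Y)|\le L|Y|$ for every interval $Y\subset X$, and if

$$|F(Y)|\le L|Y|\,(|Y|+2\delta)\quad\text{whenever $F$ is not monotonic on $Y$.}$$

A function with $|F'|,|F''|\le L$, clamped to $X$, is tame.

**(B)** *There is a constant $C$ with the following property. Let $F$ be tame with at most $m$ pieces, let $0<\gamma\le1/20$, and suppose that $\delta\le L^{-C\log(1/\gamma)}$. Then every continuous $G:X\to X$ with $|G-F|\le\delta$ satisfies $R(G)\le R(F)+\gamma$.*

Levelling $G$ on the pieces of $F$ can only increase $R(G)$, so we may assume that $G$ has at most $m$ pieces. Suppose the conclusion fails, and choose a good radius $t$ for $G$ between $R(F)$ and $R(F)+\gamma$. Then $t<3/4$ and $ts(G)<1<ts(F)$. With $\mathcal L$ the operator of $G$, the function

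$$\Psi=\sum_{q\ge0}t^q\mathcal L^q1=1+t\mathcal L\Psi$$

is nonnegative, and $\|\Psi\|\le\gamma^{-C}$ by (3).

We test $\Psi$ against a truncation of the measure used to construct models of constant slope.$^{9,11}$ Set

$$\mu_p(Y)=\sum_{q=0}^pt^q\operatorname{Var}(F^q|Y),\qquad Z=\mu_p(X).$$

Since $ts(F)>1$, we have $Z\to\infty$ as $p\to\infty$. Define $\alpha\in(0,1)$ by $L^\alpha=6/5$, and put $\xi=m^{-1/\alpha}/(3L)$. Then $\xi^{-\alpha}\le2m$, and the hypothesis on $\delta$ gives $\delta\le\xi$. With $B=\max\{10,2mZ\}$, we claim that

$$\mu_q(Y)\le B|Y|^\alpha\qquad(q\le p).\tag{4}$$

This is clear if $q=0$ or $|Y|\ge\xi$. Otherwise we use induction on $q$. If $F$ is monotonic on $Y$, then

$$\mu_q(Y)=|Y|+t\mu_{q-1}(F(Y))\le(1+0.9B)|Y|^\alpha.$$

If it is not, then $|F(Y)|\le m^{-1/\alpha}|Y|$, and

$$\mu_q(Y)\le|Y|+tm\,\mu_{q-1}(F(Y))\le(1+0.75B)|Y|^\alpha.$$

In both cases (4) follows.

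Let $\Phi$ be the distribution function of $\mu_p$, and let $\sigma(x)$ be the orientation of $F$ on the piece containing $x$. The recursion for $\mu_{p+1}$ gives $t\sigma\,d(\Phi\circ F)\ge d\Phi-dx$. By (4), $|\Phi\circ G-\Phi\circ F|\le B\delta^\alpha$. Changing variables, and then integrating by parts on each piece of $F$, we obtain

$$\begin{aligned}\int\Psi\,d\Phi&=Z+t\int\Psi\,|d(\Phi\circ G)|\ \ge\ Z+t\int\Psi\sigma\,d(\Phi\circ G)\\&\ge Z+\int\Psi\,d\Phi-\|\Psi\|\,(1+3mB\delta^\alpha).\end{aligned}$$

Cancel the integrals, divide by $Z$ and let $p\to\infty$. The result is $1\le6m^2\|\Psi\|\delta^\alpha$. This contradicts the hypothesis on $\delta$ when its constant is large enough, and (B) is proved.

These estimates carry information only when the entropy exceeds $\log(4/3)$. Smaller entropies are brought into that range by period doubling, in the following form of a classical fact.$^{12}$

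**(C)** *Let $g$ be an analytic self-map of an interval $J$ with $0<h(g)<\frac12\log2$. Then $J$ contains intervals $J'$ and $J''$ with disjoint interiors such that $g(J')=J''$, $g(J'')=J'$ and $h(g^2|J')=2h(g)$.*

The map has an ergodic measure of maximal entropy,$^{13}$ which is non-atomic. Choose $x_0$ whose orbit $(x_i)$ is dense in the support of this measure and which is recurrent under $G=g^2$. Let $\Lambda_0$ and $\Lambda_1$ be the closures of the even and the odd points of the orbit. They are infinite and are exchanged by $g$. Every tail of the even sequence is dense in $\Lambda_0$, and likewise for $\Lambda_1$.

If $g^q(x)\le x<g(x)$ for some $x$ and some odd $q$, or if the reverse inequalities hold, then $g$ has a periodic orbit of odd period greater than one. That forces $h(g)>\frac12\log2$.$^{14}$ So each $x_i$ lies weakly to one side of the whole set $\Lambda$ of the opposite parity. If even points lay on both sides of $\Lambda_1$, every odd point would have to be an extreme point of $\Lambda_0$, which is impossible. We may therefore suppose that $b=\max\Lambda_0\le\min\Lambda_1$. There is a fixed point $z$ of $g$ between these two values.

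Let $p$ be the least fixed point of $G$ in $[b,z]$. Then $G\le p$ on an interval that ends at $p$ and begins to the left of $b$. If $p>b$, this is because $G(x)<x$ on $[b,p)$. If $p=b$, even points accumulate at $b$ from the left and their images do not exceed $b$, so $G$ is increasing there.

Let $[v,p]$ be the largest such interval in $J$. Either $v=\min J$, or $G(v)=G(p)=p$. In the second case $G$ cannot go below $v$ on $[v,p]$, for it would then have a two-branch horseshoe and entropy at least $\log2$. Thus $[v,p]$ is invariant under $G$. It contains an even point, and so contains $\Lambda_0$.

Let $J'$ be the closure of the increasing union of the images under $G$ of the convex hull of $\Lambda_0$. Then $G(J')=J'$, and $J'$ lies to the left of $z$. Define $J''$ similarly on the right. We have $g(J')\supset J''$ and $g(J'')\supset J'$, and invariance under $G$ makes these equalities. The pair carries the measure of maximal entropy, which proves (C).

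By a *cycle* of period $N$ we mean intervals $J_i\subset I$, indexed modulo $N$, with disjoint interiors and $f(J_i)=J_{i+1}$. The entropy of $f^N$ is the same on each of them. Suppose $h=h(f)>0$, write $g_j=f^{2^j}$, and let $k\ge0$ be the least integer with $2^kh\ge\frac12\log2$. Starting from $J^0_0=I$ and applying (C) repeatedly, we obtain nested cycles $(J^j_i)$ of period $2^j$ with

$$h(g_j|J^j_i)=2^jh\qquad(1\le j\le k).\tag{5}$$

The successive images of $J'$ and $J''$ have disjoint interiors, since any overlap would be carried forward to an overlap of $J'$ and $J''$. The deepest cycle contains a critical point $c_*$ of $f$. We number the intervals so that $c_*\in J^j_0$ for every $j$. Then $J^{j+1}_i\subset J^j_i$.

The key point is that $g_j$ is not much more complicated on these intervals than $f$ is on $I$. From here on, constants depend only on $A$.

**(D)** *There are constants $C$, $K$ and $m$ with the following property. Let $(J_i)$ be a cycle of period $N$ for a map $f\in\mathcal A$ of positive entropy. Put $\lambda=1+\log(1/\min|J_i|)$, and let $\eta\le1/(C\lambda)$. On the set $\Omega_i$ of complex points within $\eta|J_i|$ of $J_i$, the iterates $f^l$ with $0\le l\le N$ are holomorphic and*

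$$|(f^l)'|\le K\,|J_{i+l}|/|J_i|.\tag{6}$$

*Moreover, $f^N$ has at most $m$ pieces on $\Omega_i\cap\mathbb R$.*

The proof adapts the smallest-interval argument for real bounds.$^{15}$ We must make it uniform when critical points collide or leave the real axis.

Put $\theta=1/(4A)$. Positive entropy gives $\max_I|f'|>1$. By the inequalities of Jensen and Harnack, $f'$ then has at most $d=d(A)$ zeros $c$ within $2\theta$ of $I$, and

$$f'(z)=\pm e^{u(z)}\prod_c(z-c),\tag{7}$$

where $u$, $u'$ and $u''$ are bounded by $C$ within $\theta$ of $I$. Let $J\subset I$ be an interval. By Markov's inequality, the modulus of the product in (7) is at least half its maximum over $J$ on a subinterval of length $|J|/C$. Since the degree is bounded, that maximum also controls the product near $J$. Hence

$$|f'(z)|\le C\,|f(J)|/|J|\quad\text{if }\operatorname{dist}(z,J)\le\theta|J|.\tag{8}$$

Let $E_c$ be the interval with ends $\operatorname{Re}c\pm\operatorname{Im}c$. For real $x$, the quantity $\operatorname{Re}(x-c)^{-2}$ is nonnegative outside $E_c$. So, away from critical points, the Schwarzian derivative satisfies

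$$Sf(x)\le(f''/f')'(x)\le C+\sum_{c:\ x\in E_c}(\operatorname{Im}c)^{-2}.\tag{9}$$

Renumber the cycle so that $J_0$ is shortest, and let $T_0$ be its real $\theta|J_0|$-neighborhood. For $i=-1,\dots,-2N$, let $T_i$ be the component of $[-\theta,1+\theta]\cap f^{-1}(T_{i+1})$ that contains $J_i$. Since $T_0$ contains no whole interval of the cycle other than $J_0$, no $T_i$ contains one other than $J_i$. A point can therefore lie in $T_i$ for at most three residues of $i$, and so in at most nine of the $T_i$.

If $T_i$ contains no end of any $E_c$, the right side of (9) is a constant $S_i$ on it. The bound on overlaps gives $\sum S_i|T_i|^2\le C$. Call $i$ *exceptional* if $T_i$ contains an end of some $E_c$ or of $[-\theta,1+\theta]$, or if $S_i|T_i|^2>1$. There are at most $C$ exceptional indices. For the other, *ordinary*, indices, $f$ maps $T_i$ diffeomorphically onto $T_{i+1}$.

The cross-ratio of intervals $J\subset T$ is $|T||J|$ divided by the product of the lengths of the two components of $T\setminus J$. Maps with nonpositive Schwarzian do not decrease it.$^{15}$ On an ordinary $T_i$ with midpoint $x_i$, write $f=(f\circ v^{-1})\circ v$, where $v(x)=\tan\omega(x-x_i)$ and $Sv=2\omega^2=S_i$.$^{16}$ The first factor has nonpositive Schwarzian. The second multiplies cross-ratios by at least

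$$\bigl(\sin(\omega|T_i|)/\omega|T_i|\bigr)^2\ge\exp(-S_i|T_i|^2).$$

Any run of ordinary steps thus multiplies cross-ratios by at least $1/C$.

We now use the Koebe principle.$^{15}$ Suppose that a diffeomorphism $\varphi$ of $T$ multiplies all cross-ratios by at least $\beta>0$, and that $\varphi(T)$ contains the $\tau|\varphi(J)|$-neighborhood of $\varphi(J)$. Then $|\varphi'|$ varies on $J$ by a factor bounded in terms of $\beta$ and $\tau$. Applying this to a slightly larger $J$ also shows that $T$ contains the $\tau'|J|$-neighborhood of $J$, with $\tau'=\tau'(\beta,\tau)>0$.

Pull back from $T_0$, using this principle on the ordinary runs and (8) at the exceptional steps. There are boundedly many of each. So there is a $\tau\ge1/C$ such that every $T_i$ contains the $\tau|J_i|$-neighborhood of $J_i$. Also, along an ordinary run from $i$ to $i'$, the derivative on $J_i$ is at most $C|J_{i'}|/|J_i|$.

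For ordinary $i$, every zero $c$ satisfies $\operatorname{dist}(c,J_i)>\tau|J_i|/2$, since otherwise $T_i$ would contain the ends of $E_c$. The $J_i$ have disjoint interiors, so

$$\sum_{i\ \mathrm{ordinary}}\frac{|J_i|}{\operatorname{dist}(c,J_i)}\le C\int_I\frac{dx}{\max\{|x-\operatorname{Re}c|,\ e^{1-\lambda}\}}\le C\lambda.\tag{10}$$

To prove (6), represent the starting index in $[-2N,-N]$ and use induction on $l$. Let $z\in\Omega_i$, and let $x$ be the nearest point of $J_i$. At each earlier time $l'$, the inductive hypothesis puts the images of $z$ and $x$ within $K\eta|J_{i+l'}|$ of each other. We require $K\eta\le\min\{\theta,\tau/2\}$. At exceptional steps we bound the derivative by (8). At ordinary steps we compare it with the derivative along the orbit of $x$, using (7) and (10). This gives

$$|(f^l)'(z)|\le C_1\exp(C_2K\eta\lambda)\,|J_{i+l}|/|J_i|,$$

with $C_1$ and $C_2$ independent of $K$. Taking $K=2C_1$, and $\eta\lambda$ small enough, closes the induction. Finally, the images of $\Omega_i\cap\mathbb R$ meet critical points only at exceptional steps, and each such step multiplies the number of pieces by at most $d+1$. This proves (D). We take $m\ge d+1$, so that $f$ itself has at most $m$ pieces.

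The cycles in (5) cannot shrink too fast. Let $\lambda_j$ be the value of $\lambda$ at level $j$. By (6) and Cauchy's estimate, $|g_j''|\le C\lambda_j/|J|$ on an interval $J$ of that level. The same bound then holds for $g_{j+1}=g_j\circ g_j$, with a larger $C$. For $J=I$ it holds with $\lambda_0=1$.

On an interval $J'\subset J$ of the next level, $g_{j+1}$ has positive entropy. Its derivative therefore vanishes at one point and exceeds 1 in modulus at another. Thus $|J'|\ge|J|/(C\lambda_j)$. It follows that $\lambda_{j+1}\le\lambda_j+\log\lambda_j+C$, and so

$$\lambda_j\le C\,(j+1)\log(j+2).\tag{11}$$

We can now describe the algorithm. It does not try to decide which cycles exist. It tries a short list of intervals and keeps whatever it can certify. We may assume that $n$ exceeds a constant depending on $A$, since a smaller $n$ can be replaced by that constant. Set

$$D=n^7,\qquad L=2^{3n^2},\qquad\epsilon_j=L^{2j}\,2^{-n^4},\qquad\delta=6\epsilon_n,\qquad\gamma=2^{-2n}.$$

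These values satisfy the hypothesis of (B) on $\delta$, for maps with $2m$ pieces.

*The first step lists the intervals.* By Chebyshev interpolation,$^{17}$ compute a rational polynomial $P_0$ of degree $O(n^4)$ such that $|P_0-f|$ and $|P_0'-f'|$ are at most $\epsilon_0$ on $I$. This is the only use made of the values of $f$. Locate the left end of each component of $\{x\in I:|P_0'(x)|\le\epsilon_0\}$ to within $2^{-n^2-1}$, and call the resulting points *markers*. If $h>0$, these components have length at most $C\epsilon_0^{1/d}$ by (7). In that case there is a marker within $2^{-n^2}$ of $c_*$.

A *candidate* is an interval $[a2^{-l},b2^{-l}]\subset I$, with integers $a<b$ and $0\le l\le n^2$, whose ends are both within $n^52^{-l}$ of one marker. There are polynomially many candidates.

*The second step squares the map.* We build a table with levels $j=0,\dots,n$. An entry at level $j$ is an interval $X$ and a polynomial $P$ of degree at most $D$ such that

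$$|P-g_j|\le\epsilon_j\quad\text{on }X.\tag{12}$$

Level 0 holds only $(I,P_0)$. For any entry, $|P|\le2$ on $X$ and $|X|\ge2^{-n^2}$. Markov's inequality then gives $|P'|,|P''|\le L$ within $\epsilon_n$ of $X$.

For each entry $(X,P)$ at level $j$ and each candidate $X'\subset X$, we test whether

$$I\cap[P(x)-\epsilon_j,\,P(x)+\epsilon_j]\subset X\quad\text{for all }x\in X'.\tag{13}$$

If so, $g_j(X')\subset X$, and $P\circ P$ is within $2L\epsilon_j$ of $g_{j+1}$ on $X'$. We compute exactly the Chebyshev coefficients $a_i$ of $P\circ P$ on $X'$, and test whether

$$\sum_{i>D}|a_i|\le5D^2L\epsilon_j.\tag{14}$$

If this also holds, we drop those terms and round the others, with total rounding error at most $\epsilon_0$. The new polynomial is within $8D^2L\epsilon_j\le\epsilon_{j+1}$ of $g_{j+1}$. We enter it with $X'$ at level $j+1$, keeping only one entry for each candidate.

*The third step extracts a lower bound from each entry.* Write $\epsilon=\epsilon_n$. Divide $X$ into $L/\epsilon$ equal cells, and let $\hat P$ be the piecewise linear interpolant of $P$, which we evaluate only on demand. It is within $2\epsilon$ of $g_j$. Call a node a *break* if the two adjacent slopes have nonpositive product. (If $P$ is constant, we take no breaks.) There are at most $2D$ breaks. They are found by locating the zeros of $P(x+w)-P(x)$, where $w$ is the width of a cell.

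We look for a partition of $X$ at breaks, into at most $2m$ parts, for which $|\hat P^\flat-\hat P|\le4\epsilon$. Whether a part is acceptable is decided by the values of $\hat P$ at its breaks and ends, so this is a shortest-path problem of polynomial size. If there is no such partition, we discard the entry.

Otherwise let $Q$ be $\hat P^\flat$ clamped to $X$, and let $\bar g$ be $g_j$ clamped to $X$. Then $Q$ has at most $2m$ pieces, and $|Q-\bar g|\le\delta$. The map $Q$ is tame. Indeed, its slopes are zero or are slopes of $\hat P$. An interval on which it is not monotonic contains a break, and $P'$ vanishes within one cell of that break.

We can iterate $Q$ exactly, since each step is an affine map with rational coefficients of polynomial length. So (A) yields a number $\tilde R$ within $2\gamma$ of $R(Q)$. By (B) with $F=Q$, we have $R(\bar g)\le\tilde R+3\gamma$. Also $h(\bar g)\le2^jh$. Whenever $\tilde R+3\gamma<3/4$, therefore,

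$$h\ge-2^{-j}\log(\tilde R+3\gamma).\tag{15}$$

We let $h^-$ be the largest of zero and the bounds (15), rounded down by at most $\gamma$ to a nonnegative rational. We put $h^+=h^-+2^{-n}$.

The table has polynomially many entries. Rounding at each level keeps all numbers of polynomial length, and every test is rational arithmetic or root isolation for a polynomial in one variable.$^{10}$ None of the exponents depends on $A$. This proves the time bound, and (15) proves that $h^-\le h$.

It remains to show that $h\le h^+$. This is clear if $h<2^{-n}$, so suppose otherwise. Then $k\le n$ in (5). By (11), all the intervals $J^j_i$ have length at least $2^{-n^2/2}$, and (D) applies to all these cycles with $\eta=n^{-2}$. We shall show that the table contains an entry at level $k$ whose interval contains $J^k_0$.

Put $X_0=I$, and define $X_k,\dots,X_1$ in descending order as follows. Set

$$Y_k=J^k_0,\qquad Y_j=J^j_0\cup X_{j+1}\cup g_j(X_{j+1})\quad(j<k).$$

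Each $Y_j$ is an interval, because both added sets meet $J^j_0$. Choose $l$ with

$$\tfrac14n^{-4}|J^j_0|<2^{-l}\le\tfrac12n^{-4}|J^j_0|,$$

so that $l\le n^2$. Let $X_j$ be the smallest interval with ends in $2^{-l}\mathbb Z$ that contains all points of $I$ within $2^{-l}$ of $Y_j$.

We must check that the margins added in this way do not grow geometrically from level to level. Measure them by

$$\pi_j(Y)=\max_{0\le i<2^j}\ \max_{y\in Y}\ \operatorname{dist}\bigl(f^i(y),J^j_i\bigr)/|J^j_i|.$$

We have $\pi_k(Y_k)=0$, and $\pi_j(Y_j)\le\pi_{j+1}(X_{j+1})$ because the cycles are nested. Every point of $X_j$ is within $n^{-4}|J^j_0|$ of $Y_j$. So (6) gives $\pi_j(X_j)\le\pi_j(Y_j)+Kn^{-4}$, provided that $\pi_j(Y_j)\le\eta/2$. By descending induction,

$$\pi_j(X_j)\le(k-j+1)Kn^{-4}\le\eta/2.\tag{16}$$

In particular $|X_j|\le2|J^j_0|$. Since $X_j$ contains $c_*$, it is a candidate.

Suppose that $X_j$ has an entry at level $j<k$, as $X_0$ does. Then $X'=X_{j+1}$ passes the test (13), because $X_j$ contains all points of $I$ within $2^{-n^2}>2\epsilon_j$ of $g_j(X_{j+1})$.

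By (6) and (16), $g_{j+1}$ is holomorphic and bounded by 2 inside the Bernstein ellipse of $X_{j+1}$ with parameter $1+\eta/2$. Its $i$th Chebyshev coefficient therefore has modulus at most $4(1+\eta/2)^{-i}$.$^{17}$ The sum of these moduli beyond degree $D$ is at most $\epsilon_0$. The coefficients of $P\circ P$ differ from those of $g_{j+1}$ by at most $4L\epsilon_j$, and they vanish beyond degree $D^2$. So (14) holds too, and $X_{j+1}$ receives an entry. By induction, $X_k$ has an entry at level $k$.

This entry is not discarded in the third step. The map $g_k$ has at most $m$ pieces on $X_k$. Each of its turning points lies between two consecutive breaks or ends of $X_k$, and we cut at both. This makes fewer than $2m$ parts. On each of them either $\hat P$ is monotonic, or it is within $2\epsilon$ of the monotonic function $g_k$. In both cases $|\hat P^\flat-\hat P|\le4\epsilon$.

For this entry, $\bar g$ agrees with $g_k$ on the invariant interval $J^k_0$. Hence $h(\bar g)=2^kh$ and

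$$1/m\le R(\bar g)=e^{-2^kh}\le2^{-1/2}.$$

Moreover $|g_k'|,|g_k''|\le L$ on $X_k$, by (6), (16) and Cauchy's estimate (or directly, if $k=0$). So $\bar g$ is tame. We may now apply (B) in the other direction, with $F=\bar g$ and $G=Q$, to get

$$\tilde R+3\gamma\le e^{-2^kh}+6\gamma<3/4.$$

The bound (15) from this entry is therefore at least $h-6m\gamma$. Thus $h-h^-\le(6m+1)\gamma\le2^{-n}$, and the theorem is proved.

As examples, consider the polynomials of degree at most $d_0$ that map an interval into itself. After rescaling the interval to $I$, they all lie in one class $\mathcal A$, with $A$ depending only on $d_0$. For rational data of total length $b$, their entropy is therefore found to $n$ binary places in $C(d_0)(n+b)^{O(1)}$ operations. This covers the invariant intervals of the quadratic and cubic maps studied in Ref. 3. In particular, the entropy of $1-ax^2$ is a polynomial-time computable function$^{18}$ of $a$ on all of $[0,2]$. By contrast, attractors in the quadratic family can have arbitrarily high computational complexity.$^{19}$

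Analyticity cannot be replaced by a bound on finitely many derivatives, even for maps with four pieces. Let $f_0$ be a smooth map that rises from 0 to 1 on $[0,\frac14]$ with $f_0(x)\ge4x$ there, falls to 0 on $[\frac14,\frac12]$, and vanishes afterwards. Its entropy is $\log2$. After $q$ evaluations, some interval of length $1/(2q+2)$ in $[\frac12,1]$ has not been examined. On it we can add a bump of bounded $C^r$ norm and height $b=(q+1)^{-r}/C$.

For the new map $f$, the image of the bump covers $I$ after $l=\lceil\log_4(1/b)\rceil$ more steps. So $\operatorname{Var}f^j\ge2\operatorname{Var}f^{j-1}+\operatorname{Var}f^{j-l-1}$. It follows that $s(f)$ is at least the positive root of $x=2+x^{-l}$, which exceeds $2+b/4$. An algorithm that achieves (1) for all these maps must distinguish $f$ from $f_0$ when $b/10>2^{-n}$. It therefore needs at least a constant times $2^{n/r}$ evaluations.

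Our exponents were chosen for ease of proof, and the algorithm has not been implemented. The argument does not give polynomial dependence on $A$ or on the degree, because the Koebe estimates deteriorate at each exceptional step. Circle maps of degree one also remain to be treated. Their small entropies can come from rotation as well as from period doubling, so they would need a replacement for (C). The estimates (A) and (B) use no analyticity, and may serve again in that setting.

---

[1] R.L. Adler, A.G. Konheim and M.H. McAndrew, Trans. Amer. Math. Soc. **114**, 309 (1965).

[2] J. Milnor, *Is entropy effectively computable?*, unpublished note (2002).

[3] N.J. Balmforth, E.A. Spiegel and C. Tresser, Phys. Rev. Lett. **72**, 80 (1994). See also J. Milnor and C. Tresser, Commun. Math. Phys. **209**, 123 (2000).

[4] P. Collet, J.P. Crutchfield and J.-P. Eckmann, Commun. Math. Phys. **88**, 257 (1983); L. Block, J. Keesling, S. Li and K. Peterson, J. Stat. Phys. **55**, 929 (1989); P. Góra and A. Boyarsky, Trans. Amer. Math. Soc. **323**, 39 (1991); T. Steinberger, J. Stat. Phys. **95**, 287 (1999); J.M. Amigó and A. Giménez, Entropy **16**, 627 (2014).

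[5] S. Gangloff, A. Herrera, C. Rojas and M. Sablik, arXiv:1906.01745.

[6] A. Dudko and M. Yampolsky, Ergod. Th. and Dynam. Sys. **36**, 2441 (2016); O.E. Lanford III, Bull. Amer. Math. Soc. **6**, 427 (1982). See also P. Hertling and C. Spandl, arXiv:1410.3277.

[7] N. Dobbs and N. Mihalache, Commun. Math. Phys. **365**, 1091 (2019). Hölder estimates for the entropy of unimodal maps, which are precursors of (B), go back to J. Guckenheimer, Lecture Notes in Mathematics **819**, 216 (1980).

[8] M. Misiurewicz and W. Szlenk, Studia Math. **67**, 45 (1980); L. Alsedà, J. Llibre and M. Misiurewicz, *Combinatorial Dynamics and Entropy in Dimension One*, 2nd ed. (World Scientific, 2000), Ch. 4.

[9] J. Milnor and W. Thurston, Lecture Notes in Mathematics **1342**, 465 (1988). For the relation to transfer operators, see V. Baladi and D. Ruelle, Ergod. Th. and Dynam. Sys. **14**, 621 (1994).

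[10] V.Y. Pan, SIAM Review **39**, 187 (1997); S. Basu, R. Pollack and M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed. (Springer, 2006), Ch. 10.

[11] W. Parry, Trans. Amer. Math. Soc. **122**, 368 (1966).

[12] L.S. Block and W.A. Coppel, *Dynamics in One Dimension*, Lecture Notes in Mathematics **1513** (1992).

[13] F. Hofbauer, Israel J. Math. **34**, 213 (1979), and **38**, 107 (1981).

[14] The periodic orbit is due to T.-Y. Li, M. Misiurewicz, G. Pianigiani and J.A. Yorke, Phys. Lett. A **87**, 271 (1982). The entropy bound is due to L. Block, J. Guckenheimer, M. Misiurewicz and L.-S. Young, Lecture Notes in Mathematics **819**, 18 (1980).

[15] W. de Melo and S. van Strien, *One-Dimensional Dynamics* (Springer, 1993). Cross-ratios and the Koebe principle are in Sec. IV.1, and Sullivan's real bounds are in Ch. VI.

[16] For cross-ratio estimates of this kind, see O.S. Kozlovski, Ann. of Math. **152**, 743 (2000).

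[17] L.N. Trefethen, *Approximation Theory and Approximation Practice* (SIAM, 2013), Chs. 8 and 21.

[18] K.-I. Ko, *Complexity Theory of Real Functions* (Birkhäuser, 1991).

[19] C. Rojas and M. Yampolsky, arXiv:1703.04660.
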